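\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Dw}{\mathrm{Diff}^\infty_\omega(\mathbb{S}^2)}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Fix}{Fix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title[Zero entropy groups on the sphere]{The Burnside problem and
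  zero entropy subgroups of $\mathrm{Diff}_\omega(\mathbb{S}^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  A group of diffeomorphisms has zero entropy if each of its elements
  has zero topological entropy. We show that a zero entropy group of
  smooth area-preserving diffeomorphisms of $\Ss^2$ either has a
  finite orbit or is smoothly conjugate to a dense subgroup of
  $\SO(3)$. If the group is finitely generated and no subgroup of
  finite index maps onto $\Z$, then it is smoothly conjugate to a
  group of rotations. This contains the theorem of Hurtado, Kocsard
  and Rodríguez-Hertz on periodic groups of bounded exponent, and
  answers their question about elliptic groups.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A group is \emph{periodic} when all its elements have finite order,
and has \emph{bounded exponent} when these orders are bounded.
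Burnside \cite{Bu} asked whether a finitely generated periodic group
must be finite. The answer is negative in general, but it is positive
for subgroups of $\mathrm{GL}_n(\C)$, by a theorem of Schur \cite{Sc}.
Ghys and Farb raised the same question for groups of homeomorphisms of
compact manifolds.

Let $\omega$ be a smooth area form on $\Ss^2$, and let $\Dw$ be the
group of $C^\infty$ diffeomorphisms that preserve it. Hurtado, Kocsard
and Rodríguez-Hertz proved the following.

\begin{theorem}[{\cite[Theorem 1.3]{HKR}}]
  \label{thm:HKR}
  A finitely generated periodic subgroup of $\Dw$ of bounded exponent
  is finite.
\end{theorem}

Guelman and Liousse \cite{GL} and Conejeros \cite{Co} obtained
finiteness results in lower regularity, for instance for groups of
bounded exponent that contain an involution and are $C^1$ or preserve
area.

The proof of Theorem~\ref{thm:HKR} starts from the observation that a
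periodic group is \emph{elliptic}: none of its elements has a
hyperbolic fixed point. This led its authors to ask how far
ellipticity alone determines the group.

\begin{question}[{\cite[Question 3.1]{HKR}}]
  \label{ques:elliptic}
  Must an elliptic subgroup of $\Dw$ be solvable or conjugate to a
  subgroup of $\SO(3)$?
\end{question}

We work under a still weaker hypothesis. Say that $G<\Dw$ has
\emph{zero entropy} if every element of $G$ has zero topological
entropy. Elliptic groups have zero entropy by Katok's theorem
\cite{Ka}. The converse fails, as the time-one map of a Hamiltonian
flow with a saddle shows. Our main results are the following.

\begin{theorem}
  \label{thm:main}
  Let $G<\Dw$ be a group of zero entropy. Then either $G$ has a finite
  orbit, or there is a $C^\infty$ diffeomorphism $h$ of $\Ss^2$ such
  that $hGh^{-1}$ is a dense subgroup of $\SO(3)$.
\end{theorem}

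The group in Theorem~\ref{thm:main} need not be finitely generated.
For finitely generated groups, the periodicity and bounded exponent in
Theorem~\ref{thm:HKR} can be replaced by two of their weak
consequences, one dynamical and one algebraic.

\begin{theorem}
  \label{thm:burnside}
  Let $G<\Dw$ be a finitely generated group of zero entropy, and
  suppose that no subgroup of finite index of $G$ maps onto $\Z$. Then
  $G$ is $C^\infty$-conjugate to a subgroup of $\SO(3)$.

  In particular, a finitely generated subgroup of $\Dw$ is finite if
  it is periodic, or if it has zero entropy and Kazhdan's property~(T).
\end{theorem}

For minimal actions it is enough to make the entropy assumption on a
normal subgroup.

\begin{theorem}
  \label{thm:normal}
  Let $\Gamma<\Dw$ act minimally on $\Ss^2$. If $\Gamma$ is not
  $C^\infty$-conjugate to a subgroup of $\SO(3)$, then every
  non-trivial normal subgroup of $\Gamma$ contains an element of
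  positive entropy.
\end{theorem}

By Theorem~\ref{thm:main}, the answer to
Question~\ref{ques:elliptic} is positive for groups without finite
orbits. In general it is negative: in \S\ref{sec:example} we give an
elliptic group that is neither virtually solvable nor conjugate into
$\SO(3)$. Area preservation cannot be omitted from
Theorem~\ref{thm:main}, since $\PSL_2(\C)$ has zero entropy and no
finite orbit. We use both smoothness and the invariant area, and we do
not settle the Burnside problem for arbitrary homeomorphisms of
$\Ss^2$.

Besides \cite{HKR}, the closest earlier work is that of Franks and
Handel. They described a single diffeomorphism of zero entropy in
\cite{FH1}. In \cite{FH2} they used this description to show that a
group of real-analytic area-preserving diffeomorphisms of $\Ss^2$ is
virtually abelian or contains a non-abelian free group, provided that
it has an element of infinite order and zero entropy with at least
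three periodic points. The smooth conjugacy in
Theorem~\ref{thm:main} may be compared with the linearization theorem
of Dolgopyat and Krikorian \cite{DK}, which concerns generators that
are close to rotations. No closeness is assumed here.

\subsection{Outline of the paper}

In \S\ref{sec:prelim} we state the known results that we use. Call an
element \emph{twisting} if it has infinite order and at least three
fixed points. The proof splits according to whether $G$ contains such
an element.

Suppose that it does. By \cite{FH1}, a twisting element of zero
entropy has invariant annuli that are filled with invariant continua
of varying rotation number. In \S\ref{sec:discs} we show that the
discs bounded by these continua, taken over all twisting elements of
$G$, never cross. A crossing would produce a linked twist map, as in
Devaney's examples \cite{De}, and hence positive entropy. So the discs
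are arranged like the branches of a tree, and each has a finite orbit
because $G$ preserves area. In \S\ref{sec:twisting} we find a finite
orbit of points. If the tree branches, we build an invariant measure
at a branch point and show that a subgroup of finite index fixes its
support pointwise. If the tree is a line, then $G$ is virtually
abelian.

The remaining case is treated in \S\ref{sec:pseudo}. We follow the
strategy of \cite{HKR}, conjugating the generators to almost conformal
maps and passing to a limit. This gives an embedding of $G$ in
$\SO(3)$. An argument of Avila, Fayad, Le Calvez, Xu and Zhang
\cite{AFLXZ} then bounds the displacement of an element in terms of
the angle of its image. When the image is dense, the pigeonhole
principle yields elements that are close to the identity in the
$C^\infty$ topology. Starting from them we run the Solovay--Kitaev
algorithm \cite{DN} inside $\Dw$, and conclude that $G$ has compact
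closure.

The main results are deduced in \S\ref{sec:proofs}.

\section{Preliminaries}
\label{sec:prelim}

We normalize $\omega$ to have total area $1$, and write $\omega(X)$
for the area of a set $X$. A \emph{disc} is an open topological disc.
It is \emph{free} for $f$ if it is disjoint from its image under $f$.

\subsection{Fixed points}
\label{sec:fixed}

An isolated fixed point of $f\in\Dw$ has index at most $1$ \cite{Si},
so $f$ has at least two fixed points. A non-trivial element of finite
order has exactly two. Every $f$-invariant disc contains a fixed
point, by Poincaré recurrence and Brouwer's plane translation theorem.

\begin{definition}
  An element of $\Dw$ is \emph{twisting} if it has infinite order and
  at least three fixed points. A subgroup of $\Dw$ is a
  \emph{pseudo-rotation group} if each of its non-trivial elements has
  exactly two fixed points.
\end{definition}

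Thus a subgroup without twisting elements is a pseudo-rotation group.

\subsection{Homeomorphisms of the open annulus}

Let $f$ be a homeomorphism of an open annulus $\A$ that is isotopic to
the identity. Let $F$ be a lift of $f$ to the universal cover, and let
$T$ generate the deck group. A lift $\tilde D$ of a disc in $\A$ is
\emph{positively returning} for $F$ if it is free for $F$ and
$F^n(\tilde D)$ meets $T^k(\tilde D)$ for some $n,k>0$.
\emph{Negatively returning} discs are defined in the same way, with
$k<0$.

\begin{theorem}[Franks {\cite[Proposition 1.3 and Theorem 2.1]{Fr}}]
  \label{thm:franks}
  Suppose that $f$ has no fixed point.
  \begin{enumerate}
  \item There is no cyclic sequence $D_1,\dots,D_l,D_{l+1}=D_1$ of
    $F$-free discs, pairwise equal or disjoint, in which each $D_i$
    has a positive iterate that meets $D_{i+1}$.
  \item If every point of $\A$ is non-wandering, then $F$ does not
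    have both a positively and a negatively returning disc.
  \end{enumerate}
\end{theorem}

Let $D\subset\A$ be a free disc with lift $\tilde D$, and let $x\in D$
have lift $\tilde x\in\tilde D$. We write $n_1<n_2<\cdots$ for the
return times of $x$ to $D$, and define $k_j\in\Z$ by
$F^{n_j}(\tilde x)\in T^{k_j}(\tilde D)$.

If $m$ is an invariant probability measure with compact support, its
\emph{translation number} $\tau_m(F)$ is the integral with respect to
$m$ of the displacement of $F$ in the angular coordinate. The map
$\tau_m$ is a homomorphism on the group of all lifts of homeomorphisms
that are isotopic to the identity and preserve $m$.

\begin{lemma}
  \label{lem:returns}
  Suppose that $f$ has no fixed point and no wandering point. Let $D$
  be a free disc and $\mu$ an invariant probability measure.
  \begin{enumerate}
  \item Either $k_j\geq j$ for all $x\in D$ and all $j$, or
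    $k_j\leq -j$ for all $x\in D$ and all $j$.
  \item For $\mu$-almost every $x\in D$ the ratio $n_j/j$ has a finite
    limit, so $\liminf\abs{k_j}/n_j>0$. If $\mu(D)>0$, the limit is at
    most $1/\mu(D)$ on a set of positive measure.
  \item For a suitable lift $F$, every compactly supported invariant
    probability measure $m$ satisfies $0<\tau_m(F)<1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  A first return with $k_1=0$, or two first returns of opposite signs,
  would give a cyclic sequence of translates of $\tilde D$, contrary to
  Theorem~\ref{thm:franks}(1). This proves (1). By Kac's lemma
  $\int_D n_1\,d\mu\leq1$, so (2) follows from Birkhoff's theorem for
  the first return map.

  For (3), let $m$ be ergodic, and take a small free disc around a
  typical point. Then $k_j/n_j\to\tau_m(F)$. Hence $\tau_m(F)\neq0$ by
  (2), and the disc is positively or negatively returning according to
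  the sign of $\tau_m(F)$. By Theorem~\ref{thm:franks}(2) this sign
  does not depend on $m$. This holds for every lift, so the numbers
  $\tau_m(F)$ lie strictly between two consecutive integers. The
  ergodic decomposition gives the same for all $m$.
\end{proof}

\subsection{Diffeomorphisms of zero entropy}

An invariant open annulus $U\subset\Ss^2$ has a compactification
$U_c$, a closed annulus to which the dynamics extends. An end is
compactified by blowing up if it is a single point, and by prime ends
otherwise. We denote the boundary circles by $\partial_\pm U$, and the
corresponding components of $\Ss^2\setminus U$ by $K_\pm$.

\begin{theorem}[Franks--Handel {\cite[Theorems 1.2, 1.4 and 1.5]{FH1}}]
  \label{thm:FH}
  Let $f\in\Dw$ be twisting and have zero entropy. The maximal
  $f$-invariant open annuli in $\Ss^2\setminus\Fix(f)$ form a
  countable family $\mathcal A(f)$ of pairwise disjoint sets, and the
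  following hold.
  \begin{enumerate}
  \item Every recurrent point outside these annuli is fixed.
  \item For $U\in\mathcal A(f)$, the rotation number
    $\rho\colon U_c\to\R/\Z$ is defined everywhere, continuous and
    non-constant.
  \item Every component $C$ of a level set of $\rho$ is invariant. If
    $C$ misses $\partial U_c$, then $U_c\setminus C$ has exactly two
    components, each containing one boundary circle.
  \item On the closed annulus obtained by blowing up any two fixed
    points of $f$, the rotation number is defined everywhere and
    continuous.
  \end{enumerate}
\end{theorem}

\subsection{$C^r$-norms and growth of derivatives}

We regard diffeomorphisms of $\Ss^2$ as maps into $\R^3$, and write
$\norm{u}_r$ for the $C^r$-norm of $u\colon\Ss^2\to\R^3$. We use the
following standard estimates; see \cite[Part II]{Ha}. In them
$g,g'\in\Dw$, and the constants depend only on $r$ and $L$.
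\begin{align}
  \norm{u}_s&\leq C\norm{u}_0^{1-s/r}\norm{u}_r^{s/r}
  &&\text{if } 0\leq s\leq r,\label{eq:interp}\\
  \norm{u\circ g}_r&\leq C\norm{u}_r
  &&\text{if }\norm{g}_r\leq L,\label{eq:right}\\
  \norm{g^{-1}}_r+\norm{gg'}_r&\leq C(\norm{g}_r+\norm{g'}_r)
  &&\text{if }\norm{g}_1,\norm{g'}_1\leq L.\label{eq:tame}
\end{align}
Since $k^{m+1}-k^m=(k-id)\circ k^m$, induction and \eqref{eq:right}
give
\begin{equation}
  \label{eq:powers}
  \norm{k^m-id}_r\leq Cm\norm{k-id}_r
\end{equation}
for $m\geq0$, as long as the right-hand side is at most $1$.

We write $\abs{g}_S$ for the word length with respect to a finite
symmetric generating set $S$.

\begin{lemma}[{\cite[Lemma 3.2]{HKR}}]
  \label{lem:subexp}
  Let $G<\Dw$ be finitely generated and elliptic. Then for every $r$,
  \[
    \lim_{n\to\infty}\frac1n\log\max_{\abs{g}_S\leq n}\norm{g}_r=0.
  \]
\end{lemma}

\section{The discs of a twisting element}
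\label{sec:discs}

In this section $G<\Dw$ has zero entropy and contains a twisting
element. We attach to $G$ a family of discs, no two of which cross.

\subsection{Levels}

Fix a twisting element $f\in G$ and an annulus $U\in\mathcal A(f)$. A
\emph{level} is a component of a level set of $\rho$ that misses
$\partial U_c$. The complement of a level $C$ in $\Ss^2$ consists of
two invariant discs $O_\pm(C)\supset K_\pm$. The levels are totally
ordered by declaring $C<C'$ when $C\subset O_-(C')$, and
$a(C):=\omega(O_-(C))$ is strictly increasing. For $C<C'$ we put
\[
  A(C,C'):=\Ss^2\setminus\big(O_-(C)\cup O_+(C')\big).
\]
This is an invariant compact subset of $U$. It is connected, being the
intersection of two continua that cover $\Ss^2$.

Choose the lift $F$ of $f|_U$ as in Lemma~\ref{lem:returns}(3). The
translation number of an ergodic measure on a level $C$ lies in
$(0,1)$ and projects to $\rho(C)$. So all invariant probability
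measures on $C$ have the same translation number $\tau(C)$. It follows
that the displacement of $F^n$ over $C$ is $n\tau(C)+o(n)$, uniformly.

A level $C$ is \emph{regular} if $a(C)$ is accumulated from both sides
by other values of $a$. All but countably many levels are regular.

\begin{lemma}
  \label{lem:levels}
  The following hold.
  \begin{enumerate}
  \item If $C<C'$, then $A(C,C')$ is a union of levels, on which
    $\rho$ takes uncountably many values.
  \item Regular levels exist. If $x\in U$ and
    $\rho(x)\neq\rho(\partial_+U)$, then $x\in O_-(C)$ for some
    regular level $C$.
  \item A regular level $C$ has zero area. There are regular levels
    $C_j^-<C<C_j^+$ with $\tau(C_j^-)\neq\tau(C_j^+)$ such that the
    sets $A(C_j^-,C_j^+)$ decrease to $C$.
  \item If $K_+$ contains two fixed points of $f$, then
    $\rho(\partial_+U)=0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
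  (1) A component of a level set that meets $A(C,C')$ is either equal
  to $C$ or $C'$, or disjoint from both. In each case it lies in
  $A(C,C')$, so it is a level. The function $\rho$ is not constant on
  the continuum $A(C,C')$, because $C\neq C'$.

  (2) Take an arc in $\R/\Z$ around $\rho(\partial_+U)$ that misses
  $\rho(x)$ and whose endpoints are not values of $\rho$ on
  $\partial U_c$. The preimage of the two endpoints separates $x$ from
  $\partial_+U$. Collapse each boundary circle to a point. A compact
  subset of a sphere that separates two points has a component that
  separates them, so we obtain a level $C_1$ with $x\in O_-(C_1)$ and
  $\rho(C_1)\neq\rho(\partial_+U)$. The same argument at a point of
  $C_1$ gives a level $C_2>C_1$, and by (1) there is a regular level
  between them. Points $x$ as in the statement exist because $\rho$ is
  not constant.

  (3) For $C'>C$ we have $a(C')\geq a(C)+\omega(C)$, so $\omega(C)=0$.
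  By (1) we can choose monotone sequences of regular levels $C_j^\pm$
  with $\tau(C_j^-)\neq\tau(C_j^+)$ and $a(C_j^\pm)\to a(C)$. The
  intersection of the sets $A(C_j^-,C_j^+)$ is a union of levels on
  which $a$ equals $a(C)$, so it is $C$.

  (4) The compact invariant set $K_+\cap\partial U$ misses every
  annulus of $\mathcal A(f)$. It contains a recurrent point $p$, which
  is fixed by Theorem~\ref{thm:FH}(1). Let $p'\neq p$ be a fixed point
  in $K_+$. The invariant disc $\Ss^2\setminus K_+$ contains a fixed
  point $p''$, which must lie in $K_-$. Then $U$ is essential in
  $\A=\Ss^2\setminus\{p',p''\}$. A recurrent point of $U$ has the same
  rotation number in $U$ and in $\A$, since both are computed from its
  returns to a small disc. Take recurrent points $x_n\in U$ tending to
  $p$. Their rotation numbers tend to $\rho(\partial_+U)$ by
  Theorem~\ref{thm:FH}(2). They also tend to the rotation number of
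  $p$ in $\A$, which is $0$, by Theorem~\ref{thm:FH}(4).
\end{proof}

\subsection{Linked twists}

\begin{lemma}
  \label{lem:linked}
  Let $C_-<C_+$ be levels of a twisting element $f\in G$ with
  $\tau(C_-)\neq\tau(C_+)$, and put $O_\pm=O_\pm(C_\pm)$. Define
  $O'_\pm$ in the same way from a twisting element $f'\in G$. Then one
  of the four sets $O_\pm\cap O'_\pm$ is empty.
\end{lemma}

\begin{proof}
  Suppose that none is empty. Let $U$ be the annulus containing
  $C_\pm$, put $A=A(C_-,C_+)$, and define $A'$ similarly. A
  \emph{crossing of $A$} is a path in $A$ with one endpoint on $C_-$
  and the other on $C_+$. Every path that meets both $O_-$ and $O_+$
  contains a crossing of $A$. The \emph{winding} of a path in $U_c$ is
  the absolute value of the change of the lifted angular coordinate
  between its endpoints.

  The disc $O'_+$ contains a path from $O_-$ to $O_+$. Take a subpath
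  in $U$ with the same property, and prolong it through $O_-$ and
  $O_+$ to the two boundary circles of $U_c$. We obtain a simple arc
  $\lambda$ joining these circles, with $\lambda\cap A\subset O'_+$.
  Paths in $U_c\setminus\lambda$ have bounded winding. The same
  applies to $O'_-$. So there is $M$ such that every path in $A$ of
  winding greater than $M$ meets both $O'_-$ and $O'_+$, and therefore
  contains a crossing of $A'$.

  In particular, a crossing of $A$ that lies in $A'$ has winding at
  most $M$. Since $\tau(C_-)\neq\tau(C_+)$, for all large $n$ the
  image under $f^n$ of every such crossing has winding greater than
  $2M+2$. This image splits into two paths of winding greater than
  $M$, so it contains two non-overlapping subpaths that are crossings
  of $A'$ and lie in $A$. The symmetric statement holds for $f'$. Fix
  $n$ large enough for both, and let $w=(f')^nf^n$. Then the image
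  under $w$ of a crossing of $A$ lying in $A'$ contains four
  non-overlapping subpaths of the same kind.

  There is a smooth path $\gamma$ of this kind. Indeed, a large
  iterate under $f$ of any smooth crossing of $A$ contains a crossing
  of $A'$ lying in $A$, and we apply $(f')^n$ to the latter. Each
  crossing of $A$ has length at least $\operatorname{dist}(C_-,C_+)$,
  so the length of $w^j(\gamma)$ is at least
  $4^j\operatorname{dist}(C_-,C_+)$. By Yomdin's theorem \cite{Yo},
  the entropy of a $C^\infty$ map bounds the exponential growth rate
  of the length of smooth curves. Hence $w\in G$ has positive entropy,
  a contradiction.
\end{proof}

\subsection{A family of discs}

The \emph{sides} of a regular level $C$ are the sets
$D_\pm(C):=\Ss^2\setminus\overline{O_\mp(C)}$. Since $C$ has zero
area, $D_\pm(C)$ is the interior of the closure of $O_\pm(C)$ and
differs from $O_\pm(C)$ by a null set. It is connected and has
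connected complement, so it is a disc.

Let $\DD$ be the set of sides of all regular levels of all twisting
elements of $G$. It is preserved by the normalizer of $G$ in $\Dw$.
For $D\in\DD$ the other side is $D^*:=\Ss^2\setminus\overline D$, and
$\omega(D)+\omega(D^*)=1$. Each member of $\DD$ is the interior of its
closure, so two nested members of the same area are equal.

\begin{proposition}
  \label{prop:discs}
  Let $D,E\in\DD$.
  \begin{enumerate}
  \item One of the following holds: $D\cap E=\emptyset$, $D\subset E$,
    $E\subset D$, or $D^*\subset E$.
  \item There are members $D'\supset\overline D$ of $\DD$ with
    $\omega(D'\setminus D)$ arbitrarily small.
  \item If $\omega(D)\leq1/2$, then any two images of $D$ under the
    normalizer of $G$ are equal or disjoint. Consequently the
    stabilizer in $G$ of every member of $\DD$ has finite index.
  \end{enumerate}
\end{proposition}

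\begin{proof}
  Let $D$ and $E$ be sides of regular levels $C$ and $C'$. Approximate
  both levels as in Lemma~\ref{lem:levels}(3), and apply
  Lemma~\ref{lem:linked} for each $j$. The same pair of signs occurs
  for infinitely many $j$. Hence some side of $C$ meets some side of
  $C'$ in a null set, which is open and so is empty. The four
  possibilities give (1). Item (2) follows from
  Lemma~\ref{lem:levels}(3).

  For (3), let $E$ be an image of $D$. If $D$ and $E$ are nested, they
  are equal. If $D^*\subset E$, then $\omega(D)=1/2$ and $D^*=E$, so
  $D$ and $E$ are disjoint. Finally, there are only finitely many
  disjoint discs of a given positive area, and $D$ and $D^*$ have the
  same stabilizer.
\end{proof}

\section{The twisting case}
\label{sec:twisting}

The purpose of this section is to prove the following.

\begin{theorem}
  \label{thm:twisting}
  Let $G<\Dw$ have zero entropy and contain a twisting element. Then
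  $G$ has a finite orbit, and a subgroup of finite index of $G$ has a
  non-trivial homomorphism to $\R$.
\end{theorem}

We keep the notation of \S\ref{sec:discs}. The homomorphism is a
difference of mean translation numbers, a device also used in
\cite{FH1,FH2}.

\begin{lemma}
  \label{lem:hom}
  Let $f\in G$ be twisting. There is a finite subset of $\DD$ such
  that the group $H_f$ of elements of $G$ preserving each of its
  members contains $f$ and has the following properties.
  \begin{enumerate}
  \item There is a homomorphism $\phi\colon H_f\to\R$ with
    $\phi(f)\neq0$.
  \item Every element of $[H_f,H_f]$ has at least three fixed points.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Choose regular levels $C_0<C<C'<C_1$ of $f$ with
  $\tau(C)\neq\tau(C')$. The open annulus
  $\A=D_-(C_1)\setminus\overline{D_-(C_0)}$ is essential in the
  annulus of $\mathcal A(f)$ that contains these levels. Approximate
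  $C$ as in Lemma~\ref{lem:levels}(3), and let $m_j$ be the normalized
  area on $D_-(C_j^+)\setminus D_-(C_j^-)$. The limits of $(m_j)$ are
  $f$-invariant measures on $C$, so $\tau_{m_j}(F)\to\tau(C)$. Do the
  same for $C'$. For large $j$ we get measures $m$ and $m'$, compactly
  supported in $\A$, with $\tau_m(F)\neq\tau_{m'}(F)$.

  Let $H_f$ be the group preserving each of the six discs used to
  define $\A$, $m$ and $m'$. It contains $f$, and it preserves $m$,
  $m'$ and each end of $\A$. The difference $\tau_m-\tau_{m'}$ does
  not depend on the choice of lift, so it defines the homomorphism
  $\phi$.

  An element $c\in[H_f,H_f]$ has a lift that is a product of
  commutators, on which $\tau_m$ vanishes. By
  Lemma~\ref{lem:returns}(3), $c$ has a fixed point in $\A$. It also
  has one in each of the invariant discs $D_-(C_0)$ and $D_+(C_1)$.
\end{proof}

The finite orbit is found in one of two ways, according to the shape
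of $\DD$.

\begin{proposition}
  \label{prop:line}
  If $\DD$ does not contain three pairwise disjoint discs, then $G$
  has an abelian subgroup of finite index.
\end{proposition}

\begin{proof}
  Fix $D_0\in\DD$, and let $\CC$ be the set of members of $\DD$ that
  contain $D_0$ or are contained in it. By
  Proposition~\ref{prop:discs}(1), for every $D\in\DD$ one of $D$ and
  $D^*$ lies in $\CC$. Two members contained in $D_0$ both miss
  $D_0^*$, so by hypothesis they meet. By
  Proposition~\ref{prop:discs}(1) they are nested. Passing to the
  other sides gives the same for two members containing $D_0$. So
  $\CC$ is totally ordered.

  The stabilizer $H$ of $D_0$ has finite index. It preserves $\CC$ and
  the area, so it preserves each member of $\CC$, and hence each
  member of $\DD$. Thus $H\subset H_f$ for every twisting element
  $f\in G$. Suppose that $c\in[H,H]$ is non-trivial. By
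  Lemma~\ref{lem:hom}(2) it has three fixed points, so it is twisting.
  Then Lemma~\ref{lem:hom}(1) gives a homomorphism $H_c\to\R$ that
  does not vanish on $c\in[H_c,H_c]$, which is absurd. So $H$ is
  abelian.
\end{proof}

\begin{proposition}
  \label{prop:branch}
  If $D_1,D_2,D_3\in\DD$ are pairwise disjoint, then the group $H$ of
  elements of $G$ preserving each of them has a global fixed point.
\end{proposition}

\begin{proof}
  \emph{Step 1: an invariant measure.} Let $\CC$ be the set of members
  of $\DD$ that contain $D_1$ and miss $D_2\cup D_3$. By
  Proposition~\ref{prop:discs}(1) it is totally ordered, so $H$
  preserves each of its members. Let $D\in\CC$, and choose $D'$ as in
  Proposition~\ref{prop:discs}(2) with $\omega(D'\setminus D)$ smaller
  than the areas of $D_2$ and $D_3$. Then $D'$ contains neither of
  these two discs. It is contained in neither, and neither contains
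  $(D')^*$, since $D'$ would then contain the other. So $D'\in\CC$.
  Thus $\CC$ has no largest element.

  Let $\Omega$ be the union of $\CC$. As $D\in\CC$ increases, the
  normalized areas on $\Omega\setminus D$ accumulate on an
  $H$-invariant probability measure $\mu$. Every compact subset of
  $\Omega$ lies in a member of $\CC$, so $\mu$ is supported on
  $\partial\Omega$. Note that $\partial\Omega$ misses $D_1$, $D_2$ and
  $D_3$.

  \emph{Step 2: if $E\in\DD$ contains at most one of $D_1,D_2,D_3$,
    then $E$ misses $\partial\Omega$.} Say that $D_i$ and $D_j$ are
  not contained in $E$. If $E$ lies in one of them we are done. The
  inclusion $D_i^*\subset E$ would give $D_j\subset E$, and likewise
  with $i$ and $j$ exchanged. So we may assume that $E$ misses $D_i$
  and $D_j$.

  Suppose that $E$ meets $\partial\Omega$. Then $E$ meets some
  $D\in\CC$, and $E\not\subset D$. One of $D_i,D_j$ is $D_2$ or $D_3$,
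  and that disc lies in $D^*$ and misses $E$. Hence
  $D^*\not\subset E$, and Proposition~\ref{prop:discs}(1) gives
  $D\subset E$. Then $D_1\subset E$, so $\{i,j\}=\{2,3\}$ and
  $E\in\CC$. Therefore $E\subset\Omega$, a contradiction.

  \emph{Step 3: $H$ fixes the support of $\mu$ pointwise.} Let
  $h\in H$ be non-trivial. It has a fixed point in each $D_i$, so it
  is twisting. Let $U\in\mathcal A(h)$. Two of these three fixed
  points lie in the same component of $\Ss^2\setminus U$, which we may
  label $K_+$. By Lemma~\ref{lem:levels}(4), $\rho(\partial_+U)=0$.

  For every regular level $C$ of $U$, the side $D_-(C)$ misses $K_+$,
  so it contains at most one of the $D_i$. By Step~2 it misses
  $\partial\Omega$. Lemma~\ref{lem:levels}(2) now shows that $\rho=0$
  on $U\cap\partial\Omega$. On the other hand, if $\mu(U)>0$, we can
  apply Lemma~\ref{lem:returns}(2) to the normalized restriction of
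  $\mu$ and to each lift of $h|_U$. This gives $\rho\neq0$ at
  $\mu$-almost every point of $U$. Hence $\mu(U)=0$.

  There are countably many annuli in $\mathcal A(h)$, and $\mu$-almost
  every point is recurrent. By Theorem~\ref{thm:FH}(1),
  $\mu(\Fix(h))=1$. Since $\Fix(h)$ is closed, it contains the support
  of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twisting}]
  The groups $H_f$ of Lemma~\ref{lem:hom} and $H$ of
  Proposition~\ref{prop:branch} have finite index, by
  Proposition~\ref{prop:discs}(3). The first provides the
  homomorphism. If $\DD$ contains three pairwise disjoint discs, the
  second provides a finite orbit. Otherwise $G$ is virtually abelian
  by Proposition~\ref{prop:line}. It then has a finite orbit, because
  every abelian group of orientation-preserving $C^1$ diffeomorphisms
  of $\Ss^2$ has a subgroup of index at most two with a global fixed
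  point \cite{FHP}.
\end{proof}

\section{The pseudo-rotation case}
\label{sec:pseudo}

In this section we prove the following.

\begin{theorem}
  \label{thm:pseudo}
  A pseudo-rotation group $G<\Dw$ satisfies one of the following.
  \begin{enumerate}
  \item $G$ is finite.
  \item $G$ has an abelian subgroup of index at most two. It has
    elements of order greater than two, and they all have the same
    fixed points.
  \item $G$ is $C^\infty$-conjugate to a dense subgroup of $\SO(3)$.
  \end{enumerate}
\end{theorem}

Here and below, infinite order counts as greater than two. Observe
that a pseudo-rotation group is elliptic. Indeed, a hyperbolic fixed
point of $g$ would have index $-1$ for $g^2$, and the other fixed
point of $g^2$ would then have index $3$, contrary to
\S\ref{sec:fixed}.

\subsection{Free discs}

The next lemma adapts \cite[Lemma 3.1]{AFLXZ}. We identify $\Ss^2$
with the Riemann sphere, and write $R_t(\zeta)=e^{2\pi it}\zeta$.

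\begin{lemma}
  \label{lem:free}
  Let $g$ be a non-trivial element of a pseudo-rotation group. Let
  $\varphi_n$ be homeomorphisms of $\Ss^2$ that send $\Fix(g)$ to
  $\{0,\infty\}$, and suppose that $\varphi_ng\varphi_n^{-1}\to R_t$
  uniformly, where $\abs t\leq1/2$. Then every free disc of $g$ has
  area at most $\abs t$. In particular $t\neq0$.
\end{lemma}

\begin{proof}
  Suppose that $D$ is free and $\omega(D)>\abs t$. Choose a prime $q$
  with $g^q\neq id$ and an integer $p$ with $\abs t<p/q<\omega(D)$.
  Neither $g$ nor $g^q$ has a fixed point in
  $\A=\Ss^2\setminus\Fix(g)$.

  Use $\varphi_n$ as a coordinate on $\A$. In it, $g$ has lifts $F_n$
  that converge on compact sets to the translation by $t$ in the
  angular direction. The translation by $qt-p<0$ has a small
  negatively returning disc with free closure, and this disc remains
  negatively returning for nearby maps. So we can fix $n$ such that,
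  with $F=F_n$, the map $T^{-p}F^q$ has a negatively returning disc.
  Likewise we can arrange that $T^pF^q$ has a positively returning
  one.

  Apply Lemma~\ref{lem:returns} to $g$, $F$ and $D$. Suppose that
  $k_j\geq j$; the other case is symmetric. There is a point $x\in D$
  that is recurrent for $g^q$ and satisfies
  $\lim j/n_j\geq\omega(D)>p/q$. Let $V\subset D$ be a disc around $x$
  that is free for $g^q$. The point $x$ returns to $V$ at infinitely
  many times $n_j$ of the form $qm$, and for large $j$ these satisfy
  $k_j\geq j>pm$. So a lift of $V$ is positively returning for
  $T^{-p}F^q$. This contradicts Theorem~\ref{thm:franks}(2) for $g^q$.
\end{proof}

\subsection{An embedding in $\SO(3)$}

For $R\in\SO(3)$ we write $\abs R\in[0,\pi]$ for its angle of
rotation, and we use the bi-invariant distance $\abs{R'R^{-1}}$.

\begin{proposition}
  \label{prop:embed}
  Let $G$ be a finitely generated pseudo-rotation group that contains
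  two non-commuting elements $a,b$ of order greater than two. Then
  there are an injective homomorphism $\Phi\colon G\to\SO(3)$ and a
  constant $C$ such that
  \begin{equation}
    \label{eq:disp}
    \norm{g-id}_0\leq C\norm{g}_1\abs{\Phi(g)}^{1/2},
    \quad\forall g\in G.
  \end{equation}
\end{proposition}

\begin{proof}
  \emph{Step 1: almost conformal conjugates.} For $\e>0$ and a tangent
  vector $v$, set
  \[
    N_\e(v):=\sup_{g\in G}e^{-\e\abs g_S}\abs{Dg(v)}.
  \]
  By Lemma~\ref{lem:subexp} only finitely many terms matter, so $N_\e$
  is a continuous family of norms. Each generator changes it by a
  factor between $e^{-\e}$ and $e^\e$. Averaging the square of a
  covector over the unit ball of $N_\e$ defines a quadratic form on
  the cotangent bundle. Its dual is the Binet--Legendre metric
  \cite{MT}. This construction commutes with linear maps, and it turns
  $e^\e$-equivalent norms into $e^{3\e}$-equivalent metrics. After a
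  uniform approximation we have a smooth metric for which the
  generators are $e^{4\e}$-bi-Lipschitz.

  Let $\e\to0$ and apply the uniformization theorem. We obtain
  orientation-preserving diffeomorphisms $h_n$ such that, for each
  $g\in G$, the quasiconformal dilatation of $g_n:=h_ngh_n^{-1}$ tends
  to $1$. After composing $h_n$ with a Möbius map, we may assume that
  $\nu_n:=(h_n)_*\omega$ has its centre of mass at the origin of
  $\R^3$ \cite{He}. Pass to a subsequence along which $\nu_n\to\nu$
  and, for every $g\neq id$, the two fixed points $z_n,z_n^*$ of $g_n$
  converge. The centre of mass of $\nu$ is the origin. So its atoms
  have mass at most $1/2$, and if one has mass $1/2$ then $\nu$
  consists of two atoms.

  \emph{Step 2: the limit of one element.} Fix $g\neq id$, and call it
  \emph{degenerate} if $z_n$ and $z_n^*$ have the same limit $p$.
  Choose Möbius maps $M_n$ that send $z_n,z_n^*$ to $0,\infty$, as
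  follows. If $g$ is not degenerate, choose them to converge. If $g$
  is degenerate, let $M_n(\zeta)=(\zeta-z_n)/(\zeta-z_n^*)$ in a
  Möbius coordinate centred at $p$. In that case $M_n\to1$ locally
  uniformly on $\Ss^2\setminus\{p\}$.

  The map $\psi_n=M_ng_nM_n^{-1}$ fixes $0$ and $\infty$ and preserves
  a finite measure of full support. Hence the unit circle meets its
  image. By the compactness of normalized quasiconformal maps
  \cite[\S II.5]{LV}, a subsequence of $\psi_n$ converges uniformly to
  a conformal map, which must be a rotation $R_t$. By a diagonal
  argument we may assume that this holds for all $g$ at once. We have
  $t\notin\Z$ by Lemma~\ref{lem:free}, and by the same lemma
  $2t\notin\Z$ if $g^2\neq id$.

  \emph{Step 3: no element is degenerate.} If $g$ is not degenerate,
  then $g_n$ converges to a Möbius map $\Phi(g)$ that is conjugate to
  $R_t$ and preserves $\nu$. If $g$ is degenerate, any limit of
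  $(M_n)_*\nu_n$ is $R_t$-invariant and gives the point $1$ a mass of
  at least $1-\nu(\{p\})\geq1/2$. So the orbit of $1$ under $R_t$ has
  exactly two points, and $\nu(\{p\})=1/2$. Therefore $g^2=id$, and
  $\nu$ consists of two atoms.

  In particular $a$ and $b$ are not degenerate, and $\Phi(a)$ and
  $\Phi(b)$ have order greater than two. Suppose that some element is
  degenerate. A Möbius map that exchanges two points is an involution,
  so $\Phi(a)$ and $\Phi(b)$ fix both atoms of $\nu$, and they
  commute. Thus $c=[a,b]\neq id$ satisfies $c_n\to id$. This is
  impossible if $c$ is not degenerate. If $c$ is degenerate with limit
  point $p$, take $y\neq p$. Then $M_n(y)$ and $M_n(c_n(y))$ both tend
  to $1$, so $R_t(1)=1$, which is again impossible.

  \emph{Step 4: conclusion.} We have obtained an injective
  homomorphism $\Phi\colon G\to\PSL_2(\C)$ under which every
  non-trivial element is sent to an elliptic Möbius map. Its image is
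  conjugate into $\SO(3)$ \cite[Theorem 4.3.7]{Be}, and we assume that
  it lies there. By Lemma~\ref{lem:free}, every free disc of $g$ has
  area at most $\abs{\Phi(g)}/2\pi$. If $g$ is $L$-Lipschitz and moves
  a point $x$ by a distance $\delta$, then the ball of radius
  $\delta/(1+L)$ around $x$ is free. This gives \eqref{eq:disp}.
\end{proof}

\subsection{Bounds on the derivatives}

In this paragraph $G$ and $\Phi$ are as in
Proposition~\ref{prop:embed}, and we assume that $\Phi(G)$ is dense.
We first approximate a small ball of $\SO(3)$, to a precision much
finer than its radius, by elements close to the identity.

\begin{lemma}
  \label{lem:net}
  There are numbers $\alpha_n\to0$, finite sets $N_n\subset G$ and
  constants $c,C>0$ with the following properties.
  \begin{enumerate}
  \item For every $r$, we have $\max_{g\in N_n}\norm{g-id}_r\to0$.
  \item Every $R\in\SO(3)$ with $\abs R\leq c\alpha_n^{1/3}$ is within
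    $C\alpha_n$ of $\Phi(N_n)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By the Tits alternative \cite{Ti}, $G$ has exponential growth. By
  the pigeonhole principle in $\SO(3)$, there are $\kappa>0$ and, for
  large $n$, elements $k=k_n\neq id$ with $\abs k_S\leq2n$ and
  \[
    0<\alpha=\alpha_n:=\abs{\Phi(k)}\leq e^{-\kappa n}.
  \]
  In what follows $o(1)$ refers to $n\to\infty$ with $r$ fixed.
  Lemma~\ref{lem:subexp} gives $\norm{k^{\pm1}}_r\leq\alpha^{-o(1)}$
  for every $r$. By \eqref{eq:disp},
  $\norm{k^{\pm1}-id}_0\leq\alpha^{1/2-o(1)}$. Interpolating by
  \eqref{eq:interp} with norms of arbitrarily high order, we get
  \[
    \norm{k^{\pm1}-id}_r\leq\alpha^{1/2-o(1)},\quad\forall r.
  \]
  By \eqref{eq:powers}, the powers $k^m$ with
  $\abs m\leq m_0:=\lfloor\alpha^{-2/5}\rfloor$ tend uniformly to the
  identity in every $C^r$-norm.

  We repeat the argument with $l=k^{m_0}$. It is bounded in every
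  $C^r$-norm, and $\abs{\Phi(l)}\leq\alpha^{3/5}$. So
  $\norm{l^{\pm1}-id}_r\leq\alpha^{3/10-o(1)}$. Since $4/15<3/10$, the
  powers $l^m$ with $\abs m\leq2\alpha^{-4/15}$ tend uniformly to the
  identity too. As $2/5+4/15=2/3$, division by $m_0$ shows that
  \[
    \max_{\abs m\leq\alpha^{-2/3}}\norm{k^m-id}_r\to0,\quad\forall r.
  \]

  Write $\Phi(k_n)=\exp(\alpha_nu_n)$ with $u_n$ a unit vector in
  $\mathfrak{so}(3)\cong\R^3$, and pass to a subsequence along which
  $u_n\to u$. By density there are $g_1,g_2,g_3\in G$ such that the
  vectors $\Phi(g_i)u$ are linearly independent. Let
  \[
    N_n:=\Big\{\prod_{i=1}^3g_ik_n^{m_i}g_i^{-1}:
    \abs{m_i}\leq\alpha_n^{-2/3}\Big\}.
  \]
  Then (1) holds. For large $n$, the maps
  $(t_1,t_2,t_3)\mapsto\prod_i\exp\big(t_i\,\Phi(g_i)u_n\big)$ are
  charts of $\SO(3)$ near the identity, with uniform bi-Lipschitz
  constants. The set $\Phi(N_n)$ is the image of the points of
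  $\alpha_n\Z^3$ with $\abs{t_i}\leq\alpha_n^{1/3}$. This gives (2).
\end{proof}

We now improve the precision by the Solovay--Kitaev algorithm, keeping
track of derivatives. It rests on two facts about $\SO(3)$; see
\cite{DN}.
\begin{itemize}
\item[(a)] Every rotation of small angle $\e$ is a commutator $[V,W]$
  with $\abs V,\abs W\leq C\e^{1/2}$.
\item[(b)] Moving such $V$ and $W$ by at most $\e$ moves $[V,W]$ by at
  most $C\e^{3/2}$.
\end{itemize}
For (a), take rotations of equal angle about orthogonal axes, and
conjugate. Fact (b) holds because the derivative of the commutator map
vanishes at $(id,id)$.

\begin{proposition}
  \label{prop:bounded}
  The group $G$ is bounded in every $C^r$-norm.
\end{proposition}

\begin{proof}
  Fix $s\geq1$. By \eqref{eq:tame} there is a constant
  $B\geq\norm{id}_{2s}+1$ with the following property. If at most five
  elements satisfy $\norm{g-id}_s\leq1$ and $\norm g_{2s}\leq H$, then
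  any product of at most five of them and their inverses has
  $C^{2s}$-norm at most $BH$.

  Take $n$ large in Lemma~\ref{lem:net}, and put
  $\eta=c\alpha_n^{1/3}$, $\e_0=C\alpha_n$ and $\e_{j+1}=\e_j^{4/3}$.
  We claim that for every $j\geq0$, each $R$ with $\abs R\leq\eta$ is
  within $\e_j$ of $\Phi(g)$ for some $g\in G$ with
  \begin{equation}
    \label{eq:SK}
    \norm{g-id}_s\leq1-2^{-j-1}\quad\text{and}\quad
    \norm g_{2s}\leq B^{j+1}.
  \end{equation}
  For $j=0$ this is Lemma~\ref{lem:net}. Assume the claim for $j$, and
  let $g$ approximate $R$. The constants $C$ below depend neither on
  $j$ nor on $n$.

  By (a), $R\Phi(g)^{-1}=[V,W]$ with
  $\abs V,\abs W\leq C\e_j^{1/2}$. This is at most $\eta$ when $n$ is
  large, since $\alpha_n^{1/2}=o(\alpha_n^{1/3})$. Approximate $V$ and
  $W$ within $\e_j$ by the images of elements $v,w$ that satisfy
  \eqref{eq:SK}, and put $d=[v,w]$. By (b), $\Phi(dg)$ is within
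  $C\e_j^{3/2}\leq\e_{j+1}$ of $R$. Both $d$ and $dg$ have
  $C^{2s}$-norm at most $B^{j+2}$.

  Moreover $\abs{\Phi(d)}\leq2\e_j$ and $\norm d_1\leq C$, so
  \eqref{eq:disp} gives $\norm{d-id}_0\leq C\e_j^{1/2}$. By
  \eqref{eq:right} and \eqref{eq:interp},
  \[
    \norm{dg-g}_s\leq C\norm{d-id}_s\leq C\e_j^{1/4}B^{(j+2)/2}.
  \]
  Since $\e_j=\e_0^{(4/3)^j}$, the right-hand side is at most
  $2^{-j-2}$ for all $j$ once $n$ is large. So $dg$ satisfies
  \eqref{eq:SK} for $j+1$, and the claim is proved.

  Thus the image of $\{g\in G:\norm{g-id}_s\leq1\}$ is dense in the
  ball of radius $\eta$. Taking finitely many translates, we obtain a
  $C^s$-bounded set $\mathcal B\subset G$ whose image is dense in
  $\SO(3)$. Given any $g\in G$, choose $b_j\in\mathcal B$ with
  $\Phi(b_j)\to\Phi(g)$. The maps $g^{-1}b_j$ are bounded in $C^1$, so
  $b_j\to g$ uniformly by \eqref{eq:disp}. By the Arzelà--Ascoli
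  theorem the convergence holds in $C^{s-1}$. Hence
  $\norm g_{s-1}\leq\sup_{b\in\mathcal B}\norm b_{s-1}$, a bound that
  does not depend on $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
  Suppose first that $G$ is non-trivial and $g^2=id$ for all $g\in G$.
  Then $G$ is abelian, and it preserves the two fixed points of a
  non-trivial element. So a subgroup of index at most two fixes a
  point. The derivative at that point embeds this subgroup in
  $\{\pm I\}$. Hence $G$ is finite.

  Suppose next that there are elements of order greater than two, and
  that they all commute. If $a$ and $b$ are two of them, then $b$
  preserves $\Fix(a)$. It cannot exchange these two points, since
  $b^2$ would then have four fixed points. So $\Fix(a)=\Fix(b)$. Let
  $N$ be the abelian group that these elements generate. If
  $g\notin N$, then every element of $gN$ is an involution, so $g$
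  acts on $N$ by inversion. A product of two such elements centralizes
  $N$, so it does not act by inversion, and it lies in $N$. Thus $N$
  has index at most two, and we are in case (2).

  Finally, suppose that $a,b\in G$ have order greater than two and do
  not commute. Let $G_0$ be a finitely generated subgroup containing
  them, and embed it in $\SO(3)$ by Proposition~\ref{prop:embed}. The
  image is not conjugate into $\mathrm O(2)$, where elements of order
  greater than two commute. So it is dense or has order at most $60$.
  If every such $G_0$ is finite, then $G$ is finite.

  Otherwise, fix an infinite $G_0$. By
  Proposition~\ref{prop:bounded}, its closure $K$ in $\Dw$ is a
  compact group. Averaging over $K$ gives an invariant smooth metric.
  By uniformization, $K$ is smoothly conjugate to a compact subgroup
  of $\PSL_2(\C)$, and hence to a subgroup of $\SO(3)$. This subgroup
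  is all of $\SO(3)$, because $G_0$ is not virtually abelian. For any
  $g\in G$, the closure of $\langle G_0,g\rangle$ is likewise a smooth
  conjugate of $\SO(3)$. It contains $K$, so it equals $K$. Therefore
  $G\subset K$, and we are in case (3).
\end{proof}

\section{Proofs of the main results and an example}
\label{sec:proofs}

\subsection{Proofs of Theorems~\ref{thm:main}, \ref{thm:burnside} and
  \ref{thm:normal}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  If $G$ contains a twisting element, it has a finite orbit by
  Theorem~\ref{thm:twisting}. Otherwise it is a pseudo-rotation group,
  and Theorem~\ref{thm:pseudo} applies. In the first two cases of that
  theorem $G$ has a finite orbit, and the third gives the conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:burnside}]
  A finitely generated group with a non-trivial homomorphism to $\R$
  maps onto $\Z$. So by Theorem~\ref{thm:twisting}, $G$ has no
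  twisting element. An infinite finitely generated virtually abelian
  group has a subgroup of finite index that maps onto $\Z$. Hence, by
  Theorem~\ref{thm:pseudo}, $G$ is finite or smoothly conjugate to a
  dense subgroup of $\SO(3)$. A finite group is also smoothly
  conjugate into $\SO(3)$, by averaging a metric and uniformizing.

  Periodic groups have zero entropy. Neither they nor groups with
  property~(T) have subgroups of finite index that map onto $\Z$. A
  finitely generated subgroup of $\SO(3)$ is finite if it is periodic
  \cite{Sc} or if it has property~(T) \cite{GHW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
  Let $G$ be a non-trivial normal subgroup of $\Gamma$ with zero
  entropy. Suppose that $G$ contains a twisting element. By
  Proposition~\ref{prop:discs}(3), some disc of area at most $1/2$ has
  $\Gamma$-images that are equal or disjoint. Their union is open and
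  invariant, and it is not all of the connected space $\Ss^2$. This
  contradicts minimality.

  So Theorem~\ref{thm:pseudo} applies to $G$. In case (1), the fixed
  points of the non-trivial elements of $G$ form a finite
  $\Gamma$-invariant set. In case (2), so do the fixed points of the
  elements of order greater than two. Hence we are in case (3). Then
  $G$ preserves a unique Riemannian metric of area $1$, and this
  metric has constant curvature. Since $\Gamma$ normalizes $G$, it
  preserves this metric too, so it is smoothly conjugate into
  $\SO(3)$.
\end{proof}

\subsection{An elliptic group that is not virtually solvable}
\label{sec:example}

Work in a chart in which $\omega$ is the Euclidean area form, and
choose a round disc $B_\emptyset$ in it. Define round discs $B_w$,
indexed by finite binary words, as follows. If $B_w$ has centre $c_w$
and radius $r$, then $B_{w0}$ and $B_{w1}$ have radius $r/4$ and
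centres $c_w\pm(r/2,0)$. Fix a smooth function $\chi$ on $[0,1]$ that
equals $\pi$ on $[0,4/5]$ and vanishes near $1$. Let $t_w\in\Dw$
rotate the circle of radius $xr$ about $c_w$ by the angle $\chi(x)$,
for $0\leq x\leq1$, and be the identity outside $B_w$.

\begin{proposition}
  The group $G$ generated by the maps $t_w$ is elliptic. It is neither
  virtually solvable nor conjugate to a subgroup of $\SO(3)$.
\end{proposition}

\begin{proof}
  An element $g\in G$ is a word in the maps $t_w$ with $w$ of length
  less than some $n$. The circles of radii $4r/5$ and $r$ of the
  corresponding discs cut the sphere into finitely many pieces, which
  $g$ permutes. Some power of $g$ preserves each piece. On each piece
  this power is the identity, a Euclidean isometry, or a map of the
  form $(x,\theta)\mapsto(x,\theta+\psi(x))$ in polar coordinates. So
  $\norm{g^j}_1$ grows at most linearly in $j$, and $g$ has no
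  hyperbolic fixed point.

  The group $G$ permutes the discs $B_w$ with $w$ of length $n$
  through the $n$-fold iterated wreath product of $\Z/2\Z$. This is a
  $2$-group of derived length $n$. If $G$ had a normal subgroup of
  finite index $d$ and derived length $\ell$, we would get
  $n\leq\ell+\log_2d$ for all $n$. So $G$ is not virtually solvable.
  Finally, $t_\emptyset$ fixes an open set pointwise, so it is not
  conjugate to a rotation.
\end{proof}

\end{document}
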